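\documentclass[12pt,a4paper]{article}

\usepackage{enumerate}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newtheoremstyle{Repeated}{\topsep}{\topsep}{\itshape}{}{\bfseries}{.}{ }{\thmname{#1}\thmnote{ \bfseries #3}}
\theoremstyle{Repeated}
\newtheorem{theorem-repeat}{Theorem}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\id}{id}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand\Cb{\mathbb{C}}
\newcommand\Rb{\mathbb{R}}
\newcommand\Zb{\mathbb{Z}}

\begin{document}

\title{Three-dimensional state sum models\\ and the sign problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
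\maketitle

\begin{abstract}
Three-dimensional topological field theories that can be computed with non-negative weights are studied. If such a theory has a single state on the sphere, its partition function is shown to count the homomorphisms from the fundamental group to a finite group. The weights are allowed to depend on a spin structure, but the partition function then does not. The result covers triangulation-independent state sums and also lattice models that become topological only at long distances. Every other partition function of a single phase therefore has a sign problem that no choice of lattice variables can remove. Reflection-symmetric models with several phases are shown to give sums of twisted finite gauge theories.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper determines which partition functions of three-dimensional topological phases, with or without spin structure, can be obtained from a state sum whose weights are non-negative.

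A state sum model expresses the partition function of a manifold as a sum of weights, one for each assignment of variables to the cells of a lattice. When the weights are non-negative they define a probability distribution, and the model belongs to classical statistical mechanics. It can then be sampled by Monte Carlo methods. When they have signs or phases the model is said to have a sign problem. Signs can often be removed by a change of variables, by a duality, or by passing to a different lattice model with the same behaviour at long distances. The sign problem is called intrinsic if it survives all such changes.

In two dimensions, triangulation-independent state sums were constructed by Fukuma, Hosono and Kawai \cite{FHK}. They were extended to surfaces with spin structure by Barrett and Tavares \cite{BT} and by Novak and Runkel \cite{NR}. In the basic examples of \cite{BT} the partition function is a positive number times the parity of the spin structure, so negative weights are plainly unavoidable.

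Three dimensions are much richer. There are the finite gauge theories of Dijkgraaf and Witten \cite{DW,FQ}, the models of Turaev and Viro and their generalisations \cite{TV,BW}, and versions of these on spin manifolds \cite{BGK}. The sign of the partition function no longer decides the question. The Turaev-Viro invariant of a unitary modular category is the squared modulus of the Reshetikhin-Turaev invariant \cite{Turaev}, so it is never negative, although the $6j$-symbols in its definition have signs.

Several obstructions to removing signs are known. Hastings \cite{Hastings} proved that the double semion phase has no sign-free commuting Hamiltonian, under a condition of local topological order. Ringel and Kovrizhin \cite{RK} and Golan, Smith and Ringel \cite{GSR} derived obstructions from chirality. Smith, Golan and Ringel \cite{SGR} argued that in a sign-free model the Dehn twist of a torus acts by a permutation, so that the topological spins form complete sets of roots of unity. Seo et al.\ \cite{Seo} proposed the positivity of the higher Gauss sums as a further test. These are necessary conditions, and the general ones among them use only the torus or the lens spaces. In the other direction, the gauge theory of a finite group with no twist is sign-free by its construction. It is shown here that these gauge theories give all of the sign-free partition functions.

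The paper is arranged as follows. In \S\ref{sec:models} a topological field theory is called non-negative if it has bases in which every bordism is a matrix with non-negative entries. A sign-free regularisation is a sequence of lattice amplitudes with non-negative entries that converges to the theory. A triangulation-independent state sum with non-negative weights is a special case, but no exact invariance is required of a regularisation. The two notions turn out to agree.

\begin{theorem-repeat}[\ref{theo:lattice}]
A theory has a sign-free regularisation if and only if it is non-negative.
\end{theorem-repeat}

A theory is called simple if its state space on $S^2$ is one-dimensional, which means that it describes a single phase. In \S\ref{sec:knots} it is shown that a simple non-negative theory has a distinguished state on the torus. A knot whose boundary torus is in this state is called flat. Surgery on a flat knot does not change the weight, and flatness depends only on the homotopy class of the knot. In \S\ref{sec:group} the flat knots are assembled into a random normal subgroup of the fundamental group. Its index is bounded, and its distribution is governed by a bordism class. This leads to the main result.

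\begin{theorem-repeat}[\ref{theo:main}]
Let $Z$ be a simple non-negative theory. Then there is a finite group $G$ such that
\begin{equation*}
Z(M)=\frac{|\Hom(\pi_1M,G)|}{|G|}
\end{equation*}
for every closed connected spin three-manifold $M$.
\end{theorem-repeat}

Every finite group occurs. The theorem does not assume that $Z$ is unitary or that it comes from a tensor category. It shows that a single phase whose partition function detects spin structures has an intrinsic sign problem. The same holds for the $\SU(2)$ Turaev-Viro model at every level (example \ref{ex:TV}).

Twisted gauge theories can appear when several phases coexist. It is shown in \S\ref{sec:phases} that, for reflection-symmetric models, nothing else can (theorem \ref{theo:phases}). A consequence for categorification is given in \S\ref{sec:cat}.

The closest algebraic precedent is the theorem of Lu, Yan and Zhu \cite{LYZ} that a finite-dimensional Hopf algebra with a positive basis comes from a factorisation of a finite group. The last part of the proof uses the relation between surgery and bordism as in Kreck \cite{Kreck}. It also uses an expansion in characters of bordism groups, with M\"obius inversion, of the kind applied to field theories by Reutter and Schommer-Pries \cite{RSP}.

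There are three limits to the scope of the results. The conclusion concerns the partition function, and an equivalence of anyon categories is not proved. A regularisation has to be defined on all bordisms, so the conjecture of \cite{Hastings} about individual wavefunctions is not settled. Finally, methods in which signs cancel only after some of the variables have been summed, such as the use of fermion determinants, are not covered unless they yield non-negative matrices for bordisms.

\section{Sign-free state sum models}\label{sec:models}

\subsection{Non-negative theories}

All manifolds are smooth, compact and oriented. A \emph{theory} is a symmetric monoidal functor $Z$ from the category of closed spin surfaces and three-dimensional spin bordisms to the category of finite-dimensional complex vector spaces \cite{Atiyah}. A theory on oriented bordisms is included by ignoring the spin structure. Nothing is lost in this way, since every oriented three-manifold has a spin structure. The theory is \emph{simple} if $\dim Z(S^2)=1$.

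\begin{definition}\label{def:nonneg}
A theory is non-negative if there is a basis $X(\Sigma)$ of $Z(\Sigma)$ for each connected surface $\Sigma$ such that, using the product bases for disconnected surfaces, every bordism has a matrix with non-negative real entries. The elements of $X(\Sigma)$ are called states.
\end{definition}

\begin{example}[Finite gauge theory]\label{ex:gauge}
Let $G$ be a finite group. Label the oriented edges of a triangulation by elements of $G$. Give a triangle the weight $1$ if the product around it is the identity and $0$ otherwise, and give each vertex the weight $|G|^{-1}$. The resulting theory \cite{DW,FQ} is simple and non-negative, with states the isomorphism classes of $G$-bundles on a surface. Its partition function on a connected manifold is $|\Hom(\pi_1M,G)|/|G|$.
\end{example}

\subsection{Lattice regularisations}

A lattice model on a bordism $W$ gives a matrix whose rows and columns are the values of the lattice variables on the two ends. If the model is described by a theory $Z$ at long distances then, as the lattice is refined, this matrix approaches $Z(W)$ acting on the ground states, after division by a positive constant. The next definition retains only this property.

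\begin{definition}\label{def:reg}
A sign-free regularisation of a theory $Z$ consists of the following data for $n=1,2,\ldots$.
\begin{enumerate}
\item For each connected surface $\Sigma$, a finite set $S_n(\Sigma)$ and linear maps
$$i_n\colon Z(\Sigma)\to\ell^2(S_n(\Sigma)),\qquad p_n\colon\ell^2(S_n(\Sigma))\to Z(\Sigma)$$
with $p_ni_n=\id$ and with norms bounded in $n$. Products and tensor products are used for disconnected surfaces.
\item For each bordism $W$, a matrix $T_n(W)$ with non-negative entries such that, in the operator norm,
\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\|T_n(W)-i_nZ(W)p_n\|=0.
\end{equation}
\end{enumerate}
\end{definition}

Suppose that a state sum has non-negative weights and that its matrix for a bordism does not depend on the triangulation of the interior. The matrix of a cylinder is then a projector, and the associated theory is defined on the images of these projectors \cite{TV}. This is a regularisation that is constant in $n$. The weights may depend on any local data representing the spin structure.

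\begin{theorem}\label{theo:lattice}
A theory has a sign-free regularisation if and only if it is non-negative.
\end{theorem}

\begin{proof}
A non-negative theory is its own regularisation, with $S_n=X$.

For the converse, fix a free ultrafilter and take all limits along it. For a connected surface $\Sigma$, let $\mathcal H$ be the space of bounded sequences $v_n\in\ell^2(S_n(\Sigma))$ modulo those whose norm tends to zero. It is the complexification of the space $\mathcal H_\Rb$ of real sequences. The pointwise maximum $v\vee v'$ makes $\mathcal H_\Rb$ a vector lattice with a closed positive cone.

The maps $i_n$ and $p_n$ induce maps $i$ and $p$ with $pi=\id$. By \eqref{eq:limit} for the cylinder, the projector $P=ip$ preserves $\mathcal H_\Rb$ and its positive cone. The space $P\mathcal H_\Rb$ with the induced order is therefore a vector lattice, the least upper bound of $v$ and $v'$ being $P(v\vee v')$. In a finite-dimensional vector lattice with a closed positive cone, the cone is generated by a basis \cite{Schaefer}. Let $X(\Sigma)$ be the corresponding basis of $Z(\Sigma)$, and write $x^*$ for the elements of the dual basis.

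For $x\in X(\Sigma)$ the vector $ix$ lies in the positive cone, and the functional $x^*p$ is non-negative on that cone. So the columns $i_nx$ and the rows $x^*p_n$ are bounded, and they differ from columns and rows with non-negative entries by terms that tend to zero. The same is then true of their tensor products. For any bordism $W$ and product basis elements $x$ and $y$, it follows that
$$y^*Z(W)x=\lim\,(y^*p_n)\,T_n(W)\,(i_nx)\ge0.\qedhere$$
\end{proof}

Chiral theories, such as that of Reshetikhin and Turaev, obey the axioms only up to phases. If \eqref{eq:limit} holds up to phases, the same proof gives bases in which each $Z(W)$ is a phase times a non-negative matrix. Two non-negative matrices that agree up to a phase are equal. These matrices therefore form a non-negative theory, with partition function $|Z(M)|$, and the results below apply to it.

\subsection{Configurations}

From now on $Z$ is a non-negative theory. A non-negative matrix with a non-negative inverse has exactly one non-zero entry in each row and column. So a spin diffeomorphism of surfaces maps states to positive multiples of states, as in \cite{SGR}. The same remark applies to the pairing and copairing given by the bent cylinders. It shows that the states of a surface and of its reverse are dual bases, up to positive factors.

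Let $M$ be a closed spin three-manifold containing finitely many disjoint closed connected oriented surfaces. A \emph{configuration} is a choice of a state on each of them. Cutting along the surfaces divides $M$ into bordisms, and the \emph{weight} of the configuration is the product of the corresponding matrix elements. By the previous paragraph it does not depend on the orientations of the surfaces. A configuration is \emph{allowed} if its weight is positive. The following three properties are immediate from the gluing axiom.

\begin{enumerate}[(C1)]
\item Summing the weight over the states on one surface gives the weight with that surface omitted. Summing over all configurations gives $Z(M)$. Since there are no cancellations, an allowed configuration remains allowed when surfaces are forgotten. It also extends to an allowed configuration when further disjoint surfaces are added.
\item Let $R\subset M$ be a region bounded by some of the surfaces. The weight is the product of a factor for $R$ and a factor for its complement. In an allowed configuration, $R$ and its contents can therefore be replaced by any other region and contents that have the same boundary, the same boundary states and a positive factor.
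\item If two of the surfaces bound a product region, then in an allowed configuration their states correspond under the spin diffeomorphism given by the product.
\end{enumerate}

A bound on the number of states is also needed.

\begin{lemma}\label{lem:growth}
There is a constant $C$ such that $|X(\Sigma)|\le C^{g+1}$ for every connected spin surface $\Sigma$ of genus $g$.
\end{lemma}

\begin{proof}
The number $|X(\Sigma)|$ is the trace of the identity, which is $Z(\Sigma\times S^1)$ for the periodic spin structure on the circle. The surface is a composite of a disk, $g$ tori with two holes, and another disk. These pieces have only finitely many spin structures. Hence $Z(\Sigma\times S^1)$ is a composite of $g+2$ linear maps taken from a fixed finite list.
\end{proof}

\section{Flat knots}\label{sec:knots}

This section identifies, in a simple non-negative theory, the event that plays the role of trivial holonomy around a knot.

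The ball has a non-zero amplitude for the unique state on $S^2$, because the identity bordism of $S^2$ contains a ball. So $Z(S^3)>0$ and
\begin{equation}\label{eq:sum}
Z(M\#M')=\frac{Z(M)Z(M')}{Z(S^3)}.
\end{equation}
The same formula holds for the weights of configurations whose surfaces miss the connecting sphere. Throughout, $S^1\times S^2$ has the periodic spin structure, so that $Z(S^1\times S^2)=1$.

\subsection{The unknot}

The \emph{state of a knot} $K$ means the state on the boundary of a thin tubular neighbourhood $\nu(K)$. By (C1) and (C3), the choice of neighbourhood does not matter. A knot in a solid torus is called a core if it is isotopic there to the central circle.

\begin{lemma}\label{lem:cores}
Let $K$ and $K'$ be disjoint cores of a solid torus $U\subset M$. In any allowed configuration their states correspond under the spin diffeomorphism $\nu(K)\cong U\cong\nu(K')$.
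\end{lemma}

\begin{proof}
Forget all other surfaces and extend the configuration to $\partial U$. If $K'$ is now forgotten, (C3) shows that the state of $K$ corresponds to the state on $\partial U$. The same argument applies to $K'$.
\end{proof}

Write $S^3=V\cup V'$, where $V$ is the standard neighbourhood of the unknot. Let $T=\partial V$, with meridian $\mu$ bounding a disk in $V$ and longitude $\lambda$ bounding a disk in $V'$.

\begin{lemma}\label{lem:unique}
Exactly one state $o$ on $T$ is allowed in $S^3$.
\end{lemma}

\begin{proof}
The set $X_0$ of allowed states is not empty, since $Z(S^3)>0$. Consider the two-component unlink. Its components are separated by a sphere, so the allowed pairs of states form the set $X_0\times X_0$. They are also parallel cores of one solid torus, so by lemma \ref{lem:cores} either state determines the other. Hence $X_0$ has one element.
\end{proof}

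A framing of a knot $K$ identifies $\nu(K)$ with $V$. The framed knot is called \emph{even} if this identification preserves the spin structure. Every knot has even framings, and any two of them differ by an even number of twists. Surgery on an even knot gives another spin manifold.

\begin{definition}\label{def:flat}
An even knot is flat in a configuration if its state corresponds to $o$.
\end{definition}

The identification with $V$ can be changed by reversing the knot or by changing its lift to the spin structure. Both changes extend to $S^3$ and so preserve $o$. Flatness is therefore well defined.

\begin{lemma}\label{lem:disk}
A knot that bounds an embedded disk, and is framed by that disk, is even. It is flat in every allowed configuration.
\end{lemma}

\begin{proof}
The pair $(M,K)$ is the connected sum of $M$ with the unknot in $S^3$.
\end{proof}

\subsection{Surgery}

The torus $T$ can be filled on either side by a solid torus in which $\mu$ or $\lambda$ bounds a disk, and the spin structure extends uniquely in each case. Denote the amplitudes of a state $x$ for the two fillings on the side of $V$ by $a_\mu(x)$ and $a_\lambda(x)$. Those for the fillings on the side of $V'$ are $b_\mu(x)$ and $b_\lambda(x)$. Lemma \ref{lem:unique} says that $o$ is the only state with $a_\mu b_\lambda>0$. Since no reflection symmetry is assumed, the other two amplitudes need an argument.

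\begin{lemma}\label{lem:support}
The amplitude $b_\mu(o)$ is positive.
\end{lemma}

\begin{proof}
Let $A$ be the planar surface made by attaching $2n$ bands side by side to a disk, and let $H=A\times[0,1]$. This is a handlebody of genus $2n$. For each pair $p$ of bands, choose a simple closed curve $K_p$ in $A\times\{1/2\}$ that runs once over each of these two bands and over no others. It is framed by the plane.

Let $M$ be the connected sum of $n$ copies of $S^1\times S^2$, with the non-separating spheres $S_1,\ldots,S_n$. By \eqref{eq:sum}, $Z(M)>0$. For every partition $\pi=\{p_1,\ldots,p_n\}$ of the bands into pairs there is an orientation-preserving embedding $\iota_\pi\colon H\to M$ such that, for each $k$,
\begin{enumerate}[(a)]
\item the knot $\iota_\pi(K_{p_k})$ bounds a disk that induces its framing;
\item the sphere $S_k$ meets $\iota_\pi(H)$ in one cross-section of each of the two bands of $p_k$, and nowhere else.
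\end{enumerate}
To construct it, first place $H$ in the standard way in a ball that misses the spheres. Cut the planar disk bounded by $K_{p_k}$ along an arc from one band of $p_k$ to the other. Rejoin the two halves by a long strip that passes once through $S_k$ and misses the other spheres, and lengthen the two bands along the edges of this strip. The disks for different $k$ are permitted to intersect. Only the bands have to be disjoint, and this holds by general position. In the same way, by shrinking $H$ towards a graph, the images of all the $\iota_\pi$ can be made disjoint.

Choose an allowed configuration on the surfaces $\iota_\pi(\partial H)$. Each $\pi$ determines a spin structure on $H$ and a state on its boundary. By lemma \ref{lem:growth} there are at most $4^nC^{2n+1}$ possibilities for these data, whereas there are $1\cdot3\cdots(2n-1)$ partitions. For large $n$, two different partitions $\pi$ and $\pi'$ give the same data.

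Take a pair $p$ that belongs to $\pi$ but not to $\pi'$, and extend the configuration to the knot $\iota_\pi(K_p)$. This knot is flat, by (a) and lemma \ref{lem:disk}. By (C2) the contents of $\iota_\pi(H)$ can be copied into $\iota_{\pi'}(H)$. So there is an allowed configuration in which $K=\iota_{\pi'}(K_p)$ is flat.

The two bands of $p$ lie in different pairs of $\pi'$. By (b), $K$ therefore meets one of the spheres transversely in a single point. A neighbourhood of the union of $K$ with this sphere is $S^1\times S^2$ with a ball removed. The complement of $\nu(K)$ is thus the connected sum of a closed manifold with a solid torus in which $\mu$ bounds a disk. Its amplitude is a multiple of $b_\mu$, and it is positive on $o$.
\end{proof}

Let $r$ be the rotation of $T$ of order four that exchanges $\mu$ and $\lambda$, up to sign. It preserves the orientation and the spin structure. A lift to the spin structure, also denoted $r$, has finite order.

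\begin{lemma}\label{lem:rotation}
The vector $o$ satisfies $Z(r)\,o=o$.
\end{lemma}

\begin{proof}
The map $(z_1,z_2)\mapsto(z_2,z_1)$ of $S^3\subset\Cb^2$ preserves the orientation. It exchanges the two sides of $T$, and it exchanges $\mu$ and $\lambda$. By lemma \ref{lem:unique} it preserves the state $o$. So $b_\mu(o)>0$ implies $a_\lambda(o)>0$.

Applying $r$ to lemma \ref{lem:unique} shows that the image of $o$ is the only state with $a_\lambda b_\mu>0$. This image is therefore $o$ itself, and $Z(r)\,o=c\,o$ with $c>0$. Since $r$ has finite order, $c=1$.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let $M'$ be obtained from $M$ by surgery on an even knot $K$, and let $K'$ be the core of the new solid torus, framed by the meridian of $K$. Fix some surfaces outside $\nu(K)$ and states on them. Then the weight in $M$ with $K$ flat equals the weight in $M'$ with $K'$ flat.
\end{lemma}

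\begin{proof}
The new solid torus is $V$ attached by means of $r$. By lemma \ref{lem:rotation}, both flatness conditions say that the state on the common boundary torus is $o$, and $a_\lambda(o)=a_\mu(o)$. The other factors in the two weights are the same.
\end{proof}

\subsection{Homotopy}

Surgery gives a composition law for flat knots, and this in turn shows that flatness is unaffected by knotting.

\begin{lemma}\label{lem:pants}
Let $K_0$, $K_1$ and $K_2$ be the boundary curves of an embedded pair of pants, framed by that surface, and suppose that $K_1$ and $K_2$ are even. Then $K_0$ is even. It is flat in every allowed configuration in which $K_1$ and $K_2$ are flat.
\end{lemma}

\begin{proof}
Forget all other surfaces and perform surgery on $K_1$ and $K_2$. The knot $K_0$ now bounds a disk that induces its framing. If $K_1$ and $K_2$ were flat, the configuration is still allowed, by lemma \ref{lem:surgery}. Both statements follow from lemma \ref{lem:disk}.
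\end{proof}

\begin{lemma}\label{lem:homotopy}
Let $K$ and $K'$ be disjoint even knots that are freely homotopic in $M$. In any allowed configuration, if $K$ is flat then $K'$ is flat.
\end{lemma}

\begin{proof}
Call two disjoint even knots adjacent if one of the following holds.
\begin{enumerate}[(i)]
\item They are cores of a solid torus and have the same framing in it.
\item Together with an unknot framed by its disk, they bound a pair of pants that induces all three framings.
\end{enumerate}
By lemmas \ref{lem:cores}, \ref{lem:disk} and \ref{lem:pants}, a knot adjacent to a flat knot is flat. It is enough to join $K$ to $K'$ by a finite chain of adjacent knots. Indeed, adjacency survives small isotopies of the individual knots. So all the knots involved can be made disjoint, and the configuration on $K\cup K'$ extends to them by (C1).

A generic homotopy is a sequence of isotopies and crossing changes. An isotopy can be divided into short steps, which are of type (i) after a small perturbation. A crossing change is the band sum of a knot with one of its own meridians. Performing this band sum on a framed parallel copy gives a step of type (ii). These steps lead to $K'$ with some even framing. Finally, the framing can be altered by two twists in either direction, by introducing a pair of opposite curls and changing the crossing in one of them.
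\end{proof}

\section{The gauge group}\label{sec:group}

In this section the flat knots are used to compute the partition function. The theory is still simple and non-negative, and $M$ is closed and connected.

\subsection{A random normal subgroup}

The conjugacy class in $\pi_1M$ of an oriented knot $L$ is written $[L]$.

\begin{lemma}\label{lem:measure}
There is a measure $m_M$ of total mass $Z(M)$ on the set of normal subgroups $N\subset\pi_1M$ with the following property. For disjoint even knots $L_1,\ldots,L_k$ and a set $I$ of indices, the total weight of the configurations in which exactly the $L_i$ with $i\in I$ are flat is
$$m_M\{N:\ [L_i]\subset N\text{ if and only if }i\in I\}.$$
\end{lemma}

\begin{proof}
Choose disjoint even knots, one in each of the countably many conjugacy classes. For each finite subfamily, the weights give a measure on the possible sets of flat knots. These measures are consistent, by (C1). The Kolmogorov extension theorem gives a measure $m_M$ on the conjugation-invariant subsets $N$ of $\pi_1M$. The stated formula follows from lemma \ref{lem:homotopy}, by comparing each $L_i$ with the chosen knot in its class.

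It remains to check that almost every $N$ is a subgroup. It contains the identity, by lemma \ref{lem:disk}. It is closed under inverses, since flatness does not depend on the orientation of a knot. Given $g,h\in\pi_1M$, thicken an embedded wedge of two circles to a pair of pants whose boundary curves represent $g$, $h$ and $gh$. Its two bands can be twisted to make the first two curves even. By lemma \ref{lem:pants}, the set of $N$ that contain $g$ and $h$ but not $gh$ has measure zero. There are only countably many pairs $g,h$.
\end{proof}

\begin{lemma}\label{lem:index}
The measure $m_M$ is concentrated on the normal subgroups of index at most $C$, where $C$ is the constant in lemma \ref{lem:growth}.
\end{lemma}

\begin{proof}
Suppose that $g_1,\ldots,g_n$ lie in different cosets of $N$ for a set of $N$ of positive measure. Since $\pi_1M$ is countable, it is enough to show that $n\le C$.

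Let $H$ be a spin handlebody of genus $n+l$, with free generators $u_1,\ldots,u_n$ and $v_1,\ldots,v_l$ for its fundamental group. Choose disjoint even knots $K_{ij}\subset H$ representing $u_iv_j^{-1}$. For each function $f\colon\{1,\ldots,l\}\to\{1,\ldots,n\}$, choose an embedding $\iota_f\colon H\to M$ that sends $u_i$ to $g_i$ and $v_j$ to $g_{f(j)}$, up to a common conjugation. Twisting the handles makes these embeddings preserve the spin structure, and general position makes their images disjoint.

The knot $\iota_f(K_{ij})$ represents $g_ig_{f(j)}^{-1}$. By lemma \ref{lem:measure} there is an allowed configuration in which it is flat exactly when $i=f(j)$. Extend this configuration to the surfaces $\iota_f(\partial H)$.

Suppose that two different functions $f$ and $f'$ give the same state on $\partial H$. By (C2), the contents of $\iota_{f'}(H)$ can be replaced by a copy of the contents of $\iota_f(H)$. Choose $j$ with $f(j)\ne f'(j)$ and put $i=f'(j)$. In the new configuration the knot $\iota_{f'}(K_{ij})$ is not flat, although it is null-homotopic. This contradicts lemma \ref{lem:measure}.

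The $n^l$ states are therefore distinct, and $n^l\le C^{n+l+1}$. Letting $l\to\infty$ gives $n\le C$.
\end{proof}

A finitely generated group has finitely many subgroups of index at most $C$. Writing $w(M,N)=m_M\{N\}$, the partition function is thus a finite sum of non-negative terms,
\begin{equation}\label{eq:w}
Z(M)=\sum_Nw(M,N).
\end{equation}

\subsection{Bordism}

Let $Q$ be a finite group. A homomorphism $\rho\colon\pi_1M\to Q$ defines a class $[M,\rho]$ in the spin bordism group $\Omega^\Spin_3(BQ)$. This group is finite, by the Atiyah-Hirzebruch spectral sequence and the vanishing of $\Omega_3^\Spin$. Addition is given by connected sum. The class of $S^1\times S^2$ is zero for every $\rho$, since all the data extend over $S^1\times B^3$. By adding such summands, every class can be represented with $M$ connected and $\rho$ surjective.

\begin{lemma}\label{lem:bordism}
There is a function $f_Q\colon\Omega^\Spin_3(BQ)\to[0,\infty)$ such that
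$$w(M,\ker\rho)=f_Q[M,\rho]$$
for every surjective $\rho\colon\pi_1M\to Q$.
\end{lemma}

\begin{proof}
First let $M'$ be obtained from $M$ by surgery on an even knot $K$, with $K'$ as in lemma \ref{lem:surgery}. The quotient of $\pi_1M$ by $[K]$ and the quotient of $\pi_1M'$ by $[K']$ are the same group $\Gamma$. Each conjugacy class of $\Gamma$ is represented by an even knot outside $\nu(K)$. By lemmas \ref{lem:surgery} and \ref{lem:measure}, the restriction of $m_M$ to the subgroups containing $[K]$ and the restriction of $m_{M'}$ to those containing $[K']$ give the same measure on the normal subgroups of $\Gamma$. So $w(M,\ker\rho)$ is unchanged by surgery on an even knot in $\ker\rho$. The induced homomorphism on the new manifold is again surjective.

Now let $(M,\rho)$ and $(M',\rho')$ be bordant, with both homomorphisms surjective. Choose a connected spin bordism over $BQ$, and a handle decomposition of it with no $0$-handles or $4$-handles. Since $\rho$ is surjective, the core of each $1$-handle can be completed by a path in $M$ to a circle whose image in $Q$ is trivial. Perform surgery on this circle in the interior of the bordism, with the framing compatible with the spin structure. The map to $BQ$ extends, and the effect is to replace the $1$-handle by a $2$-handle. The $3$-handles are treated in the same way from the other end, using $\rho'$.

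The resulting bordism has only $2$-handles. Since it is spin and maps to $BQ$, they are attached along even knots whose images in $Q$ are trivial. The first paragraph applies to each handle in turn.
\end{proof}

For a finite group $P$ and a character $\omega$ of $\Omega_3^\Spin(BP)$, define
\begin{equation}\label{eq:Phi}
\Phi_{P,\omega}(M)=\sum_{\rho\in\Hom(\pi_1M,P)}\omega[M,\rho].
\end{equation}
The function $\Phi_{P,\omega}/|P|$ is the partition function of the gauge theory of $P$ twisted by $\omega$. The properties of the bordism group noted above give
\begin{gather}
\Phi_{P,\omega}(M\#M')=\Phi_{P,\omega}(M)\,\Phi_{P,\omega}(M'),\label{eq:Phimult}\\
\Phi_{P,\omega}(S^3)=1,\qquad\Phi_{P,\omega}(S^1\times S^2)=|P|.\label{eq:Phivalues}
\end{gather}

\begin{lemma}\label{lem:expansion}
On connected manifolds, $Z$ is a finite linear combination of the functions $\Phi_{P,\omega}$.
\end{lemma}

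\begin{proof}
A normal subgroup with quotient isomorphic to $Q$ is the kernel of $|\Aut Q|$ surjections. Expand $f_Q=\sum_\omega\hat f_Q(\omega)\,\omega$ in characters. Then \eqref{eq:w} and lemma \ref{lem:bordism} give
$$Z(M)=\sum_{Q,\omega}\frac{\hat f_Q(\omega)}{|\Aut Q|}\sum_{\rho\text{ onto }Q}\omega[M,\rho],$$
where $Q$ runs over the isomorphism classes of groups of order at most $C$. Every homomorphism to $Q$ maps onto exactly one subgroup. M\"obius inversion on the lattice of subgroups therefore gives integers $c(P,Q)$, with $c(Q,Q)=1$, such that
\begin{equation}\label{eq:expansion}
Z=\sum_{Q,\omega}\frac{\hat f_Q(\omega)}{|\Aut Q|}\sum_{P\subset Q}c(P,Q)\,\Phi_{P,\,\omega|_P}.
\end{equation}
Here $\omega|_P$ is the pull-back of $\omega$ to $\Omega_3^\Spin(BP)$.
\end{proof}

\subsection{The partition function}

Closed connected spin three-manifolds form a monoid under connected sum. By Dedekind's lemma, distinct homomorphisms from a monoid to the multiplicative monoid $\Cb$ are linearly independent. Combining this with the positivity of the $f_Q$ gives the main result.

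\begin{theorem}\label{theo:main}
Let $Z$ be a simple non-negative theory. Then there is a finite group $G$ such that
\begin{equation}\label{eq:main}
Z(M)=\frac{|\Hom(\pi_1M,G)|}{|G|}
\end{equation}
for every closed connected spin three-manifold $M$.
\end{theorem}

\begin{proof}
Since $Z(S^3)>0$, not all of the $f_Q$ vanish. Let $\mathcal Q$ be the finite set of groups of the largest order among those with $f_Q\ne0$. Choose $G\in\mathcal Q$ so that $\Phi_{G,1}$ is maximal, in the pointwise partial order, among the functions $\Phi_{Q,1}$ with $Q\in\mathcal Q$.

Consider a term of \eqref{eq:expansion} with a non-zero coefficient whose function $\Phi_{P,\,\omega|_P}$ equals $\Phi_{G,1}$. Evaluating on $S^1\times S^2$ gives $|P|=|G|$, so $P=Q\in\mathcal Q$. Then
$$\Phi_{G,1}=|\Phi_{Q,\omega}|\le\Phi_{Q,1},$$
and maximality forces $\Phi_{Q,\omega}=\Phi_{Q,1}$. Every summand in \eqref{eq:Phi} has modulus one, so every summand equals one, for all $M$. Hence $\omega=1$.

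The coefficient of such a term is $\hat f_Q(1)/|\Aut Q|$. This is positive, because $\hat f_Q(1)$ is the average of a non-negative function that is not zero. The term with $P=Q=G$ and $\omega=1$ is of this kind. So when equal functions in \eqref{eq:expansion} are collected, $\Phi_{G,1}$ has a positive coefficient.

By \eqref{eq:sum}, \eqref{eq:Phimult} and \eqref{eq:Phivalues}, the function $Z/Z(S^3)$ and all the $\Phi_{P,\omega}$ are monoid homomorphisms. Dedekind's lemma now shows that $Z/Z(S^3)=\Phi_{G,1}$. Finally, $Z(S^1\times S^2)=1$ gives $Z(S^3)=1/|G|$.
\end{proof}

Theorem \ref{theo:lattice} and example \ref{ex:gauge} turn this into a characterisation.

\begin{corollary}\label{cor:sign}
A function on closed connected spin three-manifolds is the partition function of a simple theory with a sign-free regularisation if and only if it has the form \eqref{eq:main}. In particular, such a partition function does not depend on the spin structure.
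\end{corollary}

\begin{example}[Turaev-Viro models]\label{ex:TV}
For $\SU(2)$ at level $k\ge1$, the dimensions and twists of the simple objects $j=0,\ldots,k$ are
$$d_j=\frac{\sin\big((j+1)\pi/(k+2)\big)}{\sin\big(\pi/(k+2)\big)},\qquad\theta_j=\exp\frac{\pi i\,j(j+2)}{2(k+2)}.$$
The Turaev-Viro theory is simple, and \cite{Turaev}
$$Z(S^3)=\frac2{k+2}\sin^2\frac\pi{k+2},\qquad Z(\Rb P^3)=Z(S^3)^2\,\Big|\sum_jd_j^2\theta_j^2\Big|^2.$$
The first number is irrational unless $k=1$, $2$ or $4$. In these three cases the second is $0$, $(2-\sqrt2)/4$ and $(2-\sqrt3)/6$ respectively. The values of \eqref{eq:main} are positive rational numbers. So none of these theories has a sign-free regularisation, even though their partition functions are never negative. The case $k=1$ is the double semion model.
\end{example}

\section{Models with several phases}\label{sec:phases}

The assumption that the theory is simple cannot be dropped from theorem \ref{theo:main}.

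\begin{example}\label{ex:Yetter}
Let $\kappa$ be a $3$-cocycle on $G$ with values in $\Zb/n$. Add to the model of example \ref{ex:gauge} a $2$-cochain with values in $\Zb/n$, whose coboundary is required to equal the pull-back of $\kappa$. This is a state sum with non-negative weights, of the kind constructed by Yetter \cite{Yetter}. With the usual normalisation its partition function is
$$\frac n{|G|}\,\big|\{\rho:\langle\rho^*\kappa,[M]\rangle=0\}\big|=\sum_{j=0}^{n-1}\frac1{|G|}\sum_\rho\exp\Big(\frac{2\pi ij}n\langle\rho^*\kappa,[M]\rangle\Big).$$
So every twisted Dijkgraaf-Witten partition function is a summand of a sign-free one.
\end{example}

A non-negative theory on oriented bordisms is called \emph{reflection-symmetric} if reflecting a bordism transposes its matrix. Such a theory is unitary, with the states as orthonormal bases. A unitary theory is a finite direct sum of simple unitary theories $Z_i$, and $Z(M)=\sum_iZ_i(M)$ for connected $M$ \cite{DJ,Sawin}. The summands need not be non-negative.

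\begin{theorem}\label{theo:phases}
Let $Z_i$ be a simple summand of a reflection-symmetric non-negative theory. Then there are a finite group $P$ and a character $\omega$ of $\Omega^\Spin_3(BP)$ such that $Z_i(M)=\Phi_{P,\omega}(M)/|P|$ for every closed connected spin three-manifold $M$.
\end{theorem}

\begin{proof}
Let $X_0$ be the set of states on $T$ that are allowed in $S^3$, and now call an even knot flat if its state corresponds to any element of $X_0$. In the proof of lemma \ref{lem:expansion}, simplicity entered only through lemmas \ref{lem:disk} and \ref{lem:rotation}. These two are proved again, the second for each $o\in X_0$.

For lemma \ref{lem:disk}, forget the other surfaces, enclose the disk in a ball and extend the configuration to the boundary sphere. The ball has a positive amplitude for the state on this sphere, and so does its reflection. By (C2), the outside can be replaced by the reflected ball. The state of the knot is therefore allowed in $S^3$.

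For lemma \ref{lem:rotation}, reflection symmetry gives $a_\mu=b_\mu$ and $a_\lambda=b_\lambda$. So $X_0$ is the set where $a_\mu a_\lambda>0$, and $r$ permutes it. Two disjoint balls in a connected manifold lie in a third ball. As in lemma \ref{lem:cores}, their boundaries therefore have the same state, which will be called the label.

A state $o\in X_0$ determines the label. To see this,**take** two adjacent collars of $T$, each containing a ball. By (C2), the states on the two spheres can be chosen independently among those compatible with $o$, and yet they must agree. The label is thus computed within $T\times[0,1]$, so it is unchanged by $r$.

Conversely, the label determines $o$. Suppose that $o,o'\in X_0$ have the same label, and place the components of an unlink in two disjoint balls with this label. By (C2), the pairs of states $(o,o)$ and $(o,o')$ are both allowed. Lemma \ref{lem:cores} gives $o=o'$. It follows that $r$ fixes each state in $X_0$, and $Z(r)\,o=o$ because $r$ has finite order.

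Lemma \ref{lem:expansion} therefore holds for $Z$. On the other hand, unitarity gives $Z_i(S^3)>0$. So $Z$ is a linear combination, with positive coefficients, of the monoid homomorphisms $Z_i/Z_i(S^3)$. By Dedekind's lemma, each of these is one of the $\Phi_{P,\omega}$. The normalisation follows from $Z_i(S^1\times S^2)=1$.
\end{proof}

In particular, $Z_i(S^3)$ is the reciprocal of an integer. The theories of example \ref{ex:TV} with $k\ne1,2,4$ therefore cannot occur even as one of several coexisting phases of a reflection-symmetric statistical model.

\section{Categorical consequences}\label{sec:cat}

Non-negative matrices also arise from categories. Suppose that the state spaces of a theory are the complexified Grothendieck groups of abelian categories of finite length, and that the maps for bordisms are induced by exact functors. Suppose also that the simple objects for a disjoint union are the products of the simple objects for its components. The classes of the simple objects are then bases as in definition \ref{def:nonneg}, because each matrix element is the multiplicity of a composition factor. The same holds for additive functors between Krull-Schmidt categories, using the indecomposable objects. Call either structure a positive categorification.

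\begin{corollary}
If a simple theory has a positive categorification, then its partition function is that of an untwisted finite gauge theory.
\end{corollary}

Crane and Frenkel \cite{CF} proposed to reach four-dimensional theories by categorifying three-dimensional ones, using the positivity of the canonical bases of quantum groups. The corollary shows that, for the theories of example \ref{ex:TV}, positivity cannot extend to the state spaces of all closed surfaces and the maps of all bordisms. A categorification of these theories needs Grothendieck groups in which signs or roots of unity are available, as in derived categories or in the hopfological algebra of Khovanov \cite{Khovanov}.

The proof of theorem \ref{theo:main} is specific to three dimensions, where surgery on knots generates the bordism relation. In four dimensions a single sign-free phase can also contain $2$-form gauge fields. A classification there would need to replace the random normal subgroup of \S\ref{sec:group} by a random homotopy $2$-type, and this is left open.

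\end{document}
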